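# Exact Distance Oracles for Many Edge Faults from Restorable Tiebreaking

Claude

*Autonomous unpublished manuscript*

## Abstract

A *distance sensitivity oracle* stores a graph so that it can report the distance between two vertices after any $f$ edges fail. Duan and Ren [STOC '22] used the restoration lemma to build an exact oracle of size $O(fn^4)$ for undirected graphs. However, its query time is $f^{O(f)}$, and for $f\ge\log n$ no exact oracle of polynomial size was known to answer queries in $o(n)$ time.

We remove this barrier. For every $f=n^{o(1)}$, we give a deterministic exact oracle for weighted undirected graphs with query time $n^{o(1)}$, size $n^{4+o(1)}$, and preprocessing time $n^{6+o(1)}$. For every fixed $\varepsilon>0$, the same construction tolerates $n^{\Omega(\varepsilon^2)}$ faults with query time $O(n^\varepsilon)$. Like Bodwin and Parter, we fix a consistent selection of shortest paths from which replacement paths can be restored, and we work only with concatenations of selected paths. At a larger polynomial size, the $O(n^\varepsilon)$ query time extends to directed graphs and to vertex faults.

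## 1 Introduction

Our starting point is the theory of *shortest path restoration* of Afek, Bremler-Barr, Kaplan, Cohen, and Merritt [1]. A network $G$ is known in advance and may be preprocessed. Later, a set $F$ of at most $f$ links goes down, and we are asked for the distance between vertices $s$ and $t$ in the surviving graph $G\setminus F$. A data structure for this task is a *distance sensitivity oracle*. We would like it to be exact, to have size polynomial in $n$ with an exponent independent of $f$, and to answer a query after reading only a tiny part of the graph.

In undirected graphs, the main tool is the following structure theorem.

**Theorem 1 (Restoration Lemma [1, Theorem 2]).** *Let $G$ be an undirected graph with positive edge weights, and let $F$ be a set of at most $f$ edges. Every shortest path in $G\setminus F$ is a concatenation of at most $f+1$ shortest paths of $G$, interleaved with at most $f$ edges.*

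So a replacement path has a short description, and the difficulty is to find it. Duan and Ren [12] do so recursively. Given $s,t,F$, their oracle produces a distance bound and $\mathrm{poly}(f)$ vertices. Either the bound is the answer, or the replacement path visits one of these vertices away from its first and last pieces. The oracle tries each vertex and recurses on both sides of it. Every new vertex creates new pairs, and every new pair supplies more vertices. The size is $O(fn^4)$, but the query time is $f^{O(f)}$.

Is this explosion necessary? Constant or logarithmic query time was known earlier for one fault [8] and for two [10]. For general $f$ and integer weights at most $W$, Dey and Gupta [9] reduced the size to $O(f^4n^2\log^2(nW))$, with query time $(f\log(nW))^{O(f^2)}$. As Haeupler, Long, Roeyskoe, and Saranurak [13] point out, the query bounds of [9, 12] are superlinear in $n$ once $f=\omega(\log n)$.

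The known ways to get a polynomial dependence on $f$ each give something up:

- The algebraic oracles of van den Brand and Saranurak [4] and Karczmarz and Sankowski [15] need $\Omega(n)$ time per query, even in unweighted graphs.
- The oracles of [6, 13, 16] are approximate.
- The oracle of Harada and Terao [14] needs $n^{\Omega(f)}$ preprocessing time.

To our knowledge, it has been open whether any exact oracle of polynomial size can tolerate $\log n$ faults with sublinear query time. Our main result answers this affirmatively, and for polynomially many faults. Throughout, $\widetilde O$ hides factors polylogarithmic in $n$.

**Theorem 2 (Main Result).** *Let $G$ be an $n$-vertex undirected graph with nonnegative edge weights, and let $f\ge1$ and $1\le D\le\log n$ be integers. There is a deterministic oracle that, given any $s,t$ and any set $F$ of at most $f$ edges, returns $\mathrm{dist}_{G\setminus F}(s,t)$ in time*
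$$\widetilde O\left(f^{2D+5}\,n^{4/D}\right).$$
*It has size $n^4\cdot(O(f\log n))^{2D}$ and is built in time $n^6\cdot(O(f\log n))^{2D}$.*

We avoid the recursion by choosing intermediate points for many pairs at once. Let $b\approx n^{2/D}$. We store a route for every pair so that no edge carries more than a $1/b$ fraction of the routes. In exchange we set aside $\widetilde O(fb)$ edges, called *anchors*, and each stored route is only guaranteed to compete with routes that avoid the anchors.

A fault now spoils a small fraction of the pairs. We treat those pairs in the same way, which produces a tree of depth less than $D$. A query opens at most $f$ children of any node, so it meets few anchors in total. The root contains *all* vertex pairs, so the pairs formed by these anchors are already covered and cause no further growth.

A route can have $n$ edges, so this tree would seem to need $n^{\Omega(D)}$ space. Here, like Bodwin and Parter [3], we use a restoration lemma that holds for one fixed, *consistent* selection of shortest paths, so that an algorithm can discard all other paths. We build every route from selected paths. Restorability shows that nothing is lost, and it reduces the choice of anchors to a hitting set problem on $n^2$ paths. Consistency limits how routes can cross, and this keeps the exponent of the size at $4$.

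Several other ingredients have precedents. The alternative between a stored answer and a stored hitting set is from Duan and Ren [12]. Precomputing paths of low congestion while setting congested vertices aside is due to Probst Gutenberg and Wulff-Nilsen [17], who did so for paths with few edges. In place of a bound on the number of edges, we use the exponential prices of online routing [2]. Trees of structures that are navigated according to the faults appear in [6, 11]. Our Lemma 9 is an analogue of cuttings of line arrangements [5], and it relies on the intersection property of shortest paths exploited by Coppersmith and Elkin [7].

### 1.1 Applications

**Many faults.** Choosing $D$ gives the two bounds from the abstract.

**Corollary 3.** *Weighted undirected graphs have deterministic exact oracles with the following guarantees.*

1. *Query time $Q$, size $n^4Q$, and preprocessing time $n^6Q$, where $Q=2^{O(\sqrt{\log n\cdot\log(f\log n)})}$. In particular, $Q=n^{o(1)}$ whenever $f=n^{o(1)}$.*
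2. *For fixed $0<\varepsilon\le1$ and $f\le n^{\varepsilon^2/50}$, query time $O(n^\varepsilon)$ and size $O(n^{4+\varepsilon})$.*

For example, at $f=\log n$ the query time is $2^{O(\sqrt{\log n\log\log n})}$. The best previous bound at polynomial size was $\widetilde O(n)$, for unweighted graphs. For constant $f$, the oracles of [9, 12] remain faster, and that of [9] is also smaller. We do not reach query time $\mathrm{poly}(f,\log n)$ or near-quadratic size.

**Preprocessing.** Duan and Ren's oracle takes $n^{\Omega(f)}$ time to build, and they asked whether this can be improved. Our preprocessing exponent does not depend on $f$, at the price of an $n^{o(1)}$ factor in size and query time.

### 1.2 Other Graph Settings

Theorem 1 fails for directed graphs and for vertex faults. Our tree can still be built there, but without a restorable selection it is randomized and much larger.

**Theorem 4.** *For directed graphs with nonnegative weights, up to $f$ edge or vertex faults, and any integer $1\le D\le\log n$, there is an oracle with query time $\widetilde O(f^{2D+5}n^{4/D})$ whose size and preprocessing time are $n^{D+O(1)}$. With probability at least $1-1/n$, it answers all queries exactly.*

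For constant $D$ this size is polynomial. The proof is in Appendix A.

## 2 Tiebreaking and Base Sets

Graphs are simple, with $n\ge4$ vertices and $m\ge f$ edges. We write $w(R)$ for the length of a walk $R$. Logarithms are base $2$, and $\Lambda:=\lceil 2\log n\rceil$. Arithmetic operations take unit time, and size is measured in words.

We adapt the terminology for the two properties of tiebreaking schemes that we need from [3].

**Definition 5 (Consistent Base Sets).** A *base set* is a family of at most $n^2$ paths, called *base paths*, that is closed under taking subpaths with at least one edge. It is *consistent* if the edges shared by any two base paths form a contiguous, possibly empty, subpath of each.

**Definition 6 (Restorability).** A *$k$-route* is a walk obtained by concatenating at most $k$ base paths, called its *pieces*. A base set is *$(f,k)$-restorable* if, whenever $|F|\le f$ and distinct vertices $s,t$ are connected in $G\setminus F$, some shortest $s\leadsto t$ path in $G\setminus F$ is a $k$-route.

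Neither property suffices alone. An arbitrary consistent selection need not restore, while the family of all shortest paths can be exponentially large and inconsistent. For one fault in unweighted graphs, Bodwin and Parter restore with only two selected paths by perturbing the weights antisymmetrically. A constant factor in the number of pieces is harmless to us. We therefore keep the connecting edges of Theorem 1 and use a symmetric perturbation, which also handles weights.

**Lemma 7.** *Every undirected graph with nonnegative weights has a consistent $(f,2f+1)$-restorable base set. It can be computed in $O(n^5)$ time and stored in $O(n^2)$ words. Each base path has a name of $O(1)$ words, and in $O(1)$ time one can determine whether a given edge lies on a named base path, and at which position.*

*Proof.* Number the edges and set $w^*(e_i):=w(e_i)+\delta2^i$. Here $\delta>0$ is small enough that strict inequalities between path lengths are preserved. In every subgraph, each connected pair then has a unique $w^*$-shortest path, and this path is also shortest under $w$.

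Let $\pi(u,v)$ be this path in $G$. The base set consists of all paths $\pi(u,v)$ and all single edges, so it has at most $2\binom n2$ members. By uniqueness it is closed under subpaths. Also by uniqueness, two paths of the form $\pi(u,v)$ that share two vertices share the subpath between them. This gives consistency. Theorem 1, applied to $w^*$, gives restorability.

To compute the paths, run Dijkstra's algorithm from every vertex, comparing first by $w$ and then by the $O(m)$-bit sum of perturbations. This takes $O(n^3m)$ time. Store each resulting tree $T_u$ with parents, depths, and preorder intervals. An edge lies on $\pi(u,v)$ exactly when it belongs to $T_u$ and $v$ is in the subtree of its lower endpoint. Its position is the depth of that endpoint. ∎

From now on we fix this base set and put $k:=2f+1$.

## 3 Routing over a Restorable Base Set

We prove two lemmas. The first spreads routes out, so that one fault affects few of them. The second shows that the affected sets fit into a small collection of containers.

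### 3.1 Prices and Anchors

**Lemma 8.** *Let $(u_1,v_1),\dots,(u_N,v_N)$ be a list of pairs of distinct vertices, possibly with repetitions, and let $\tau\ge2\Lambda$. One can compute a set $A$ of edges, called anchors, and for each $i$ either a $k$-route $R_i$ from $u_i$ to $v_i$ or no route, such that:*

*(a) If a $k$-route $W$ from $u_i$ to $v_i$ contains no anchor, then $R_i$ exists and $w(R_i)\le w(W)$.*

*(b) Each edge lies on $R_i$ for at most $\tau$ indices $i$.*

*(c) $|A|=O(\Lambda+k\Lambda^2N/\tau)$.*

*The running time is $O((kN+|A|)n^2)$.*

*Proof.* Let $\eta:=2\Lambda/\tau\le1$. Give each edge a *price* $y(e)$, initially $1/m$. A base path is *cheap* if the prices of its edges sum to at most $1$, and *expensive* otherwise.

Process the list in order. Let $R_i$ be a shortest $k$-route from $u_i$ to $v_i$ whose pieces are all currently cheap, if there is one. Then multiply the price of each edge of $R_i$ by $1+\eta$, once per distinct edge. At the end, let $A$ be a greedy hitting set for the expensive base paths.

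*Property (a).* No piece of $W$ contains an anchor, so every piece is cheap at the end. Prices only increase, so every piece was cheap when $R_i$ was chosen. Thus $W$ was a candidate for $R_i$.

*Property (b).* Just before an edge is used for the $j$th time, its price is $(1+\eta)^{j-1}/m$. It lies on a cheap piece, so this price is at most $1$. Since $\log(1+\eta)\ge\eta$ for $0\le\eta\le1$, we get
$$j\le1+\frac{\log m}{\eta}\le1+\frac\tau2\le\tau .$$

*Property (c).* The distinct edges of $R_i$ have total price at most $k$ when $R_i$ is chosen. Hence the final sum $Y$ of all prices satisfies
$$Y\le1+\eta kN=1+2\Lambda kN/\tau .$$
Consider any nonempty collection of expensive base paths, and draw an edge $e$ with probability $y(e)/Y$. Each path in the collection contains $e$ with probability greater than $1/Y$. So some edge hits more than a $1/Y$ fraction of the collection. There are at most $n^2$ base paths, so the greedy algorithm stops after at most $Y\ln(n^2)+1$ choices.

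*Running time.* Traversing the trees $T_u$ gives the prices of all base paths in $O(n^2)$ time. We then find $R_i$ by $k$ rounds of Bellman–Ford, in the multigraph with one edge per cheap base path. Each greedy choice takes $O(n^2)$ time, using subtree counts in the same trees. ∎

Note that the number of edges on a route plays no role in these bounds.

### 3.2 Cutting Routes into Segments

Given a list of routes and a path $g$, let $S(g)$ be the set of routes in the list that share an edge with $g$. Put
$$B:=72k^2\Lambda^2 .$$

**Lemma 9.** *Suppose we are given at most $N\le n^2$ $k$-routes, and each edge lies on at most $\tau$ of them. In $O(k\Lambda N^2n)$ time one can compute a list of base paths, called segments, such that:*

*(a) Every edge that lies on a route lies on some segment.*

*(b) Every segment $g$ has $1\le|S(g)|\le3\tau$.*

*(c) $\sum_g|S(g)|^2\le BN^2$.*

*Proof.* The *load* of an edge is the number of routes containing it. For each power of two $h$, let $E_h$ be the set of edges with load in $[h,2h)$. At most $\Lambda+1\le2\Lambda$ of these sets are nonempty, and each nonempty one has $h\le\min(\tau,N)$. We handle them separately.

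Each edge of $E_h$ lies on at least $h$ routes. So for any subset of $E_h$, some route covers at least an $h/N$ fraction of it. A greedy cover of $E_h$ therefore uses at most $(N/h)\ln m+1\le2\Lambda N/h$ routes. These routes have at most $2k\Lambda N/h$ pieces in total.

Let $Q$ be one of these pieces, and scan it from one end. Start a segment $g$ at the first edge of $Q\cap E_h$. Extend $g$ along $Q$ for as long as $|S(g)|\le3h$. Start the next segment at the first edge of $Q\cap E_h$ after $g$, and continue in this way. The first edge of a segment has load in $[h,2h)$, so this is well defined, and (a) and (b) hold.

We now count the segments on $Q$. By consistency, any piece $Q'$ of any route meets $Q$ in a single interval of edges. If the interval is nonempty, call its first edge the *entry* of $Q'$. There are at most $kN$ entries, counted with multiplicity.

Suppose a segment $g$ stops before the end of $Q$, and let $e'$ be the next edge. More than $3h$ routes meet $g\cup\{e'\}$, and fewer than $2h$ contain the first edge of $g$. So more than $h$ routes have a piece whose entry lies after the first edge of $g$ and no later than $e'$. These ranges are disjoint for different segments on $Q$. Hence $Q$ yields at most $1+kN/h\le2kN/h$ segments.

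The contribution of $E_h$ to the sum in (c) is thus at most
$$\frac{2k\Lambda N}{h}\cdot\frac{2kN}{h}\cdot(3h)^2=36k^2\Lambda N^2 .$$
Summing over $h$ proves (c).

For each $h$, the greedy cover makes at most $N$ choices, each in $O(kNn)$ time. We then scan at most $kN$ pieces, each in $O(Nn)$ time, using the list of routes through each edge. ∎

## 4 The Oracle

### 4.1 Construction

Let $b:=\lceil n^{2/D}\rceil$ and $K:=2\Lambda f+1$. The oracle is a rooted tree. Each node $x$ has a nonempty set $P_x$ of $N_x$ unordered pairs of distinct vertices, and an anchor set $A_x$. The root has all pairs.

- **Leaves.** If $N_x\le6\Lambda b$, then $x$ is a leaf. List each pair of $P_x$ exactly $K$ times, and apply Lemma 8 with $\tau=2\Lambda$. Store the routes and the anchors.

- **Internal nodes.** Otherwise, list each pair once, and apply Lemma 8 with $\tau=N_x/(3b)\ge2\Lambda$. Store the routes and the anchors, and apply Lemma 9 to the routes. For each segment $g$, create a child whose pairs are those with a route in $S(g)$.

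If an edge $e$ lies on a route of an internal node $x$, let $\mathrm{next}(x,e)$ be the child created for the first segment in the list that contains $e$. This child contains every pair whose route at $x$ uses $e$.

**Lemma 10.** *The tree has depth at most $D-1$. Every node has $O(f^2\Lambda^3b)$ anchors. Moreover, $\sum_xN_x^2\le2n^4B^{D-1}$.*

*Proof.* A child of $x$ has at most $3\tau=N_x/b$ pairs. The root has at most $b^D$ pairs, so a node at depth $D-1$ has at most $b$ pairs and is a leaf.

By Lemma 8(c), an internal node has $O(k\Lambda^2b)$ anchors. A leaf has $O(k\Lambda N_xK)=O(f^2\Lambda^2N_x)$ anchors, which is $O(f^2\Lambda^3b)$.

By Lemma 9(c), the sum of $N_x^2$ over the nodes at depth $i$ is at most $n^4B^i$. Summing over $i\le D-1$ gives the last claim. ∎

### 4.2 Answering Queries

Fix a query $(s,t,F)$ with $s\ne t$. For distinct vertices $u,v$, the procedure $\mathrm{Descend}(u,v)$ starts at the root and acts as follows at the current node $x$.

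- If $x$ is a leaf, return the minimum length of a route stored for $\{u,v\}$ that avoids $F$, or $\infty$ if there is none.
- If $x$ is internal and has no route for $\{u,v\}$, return $\infty$.
- If $x$ is internal and its route for $\{u,v\}$ avoids $F$, return the length of that route.
- Otherwise, take any $e\in F$ on that route and move to $\mathrm{next}(x,e)$.

The pair $\{u,v\}$ belongs to every node that the procedure visits.

**Algorithm 1 (Query).**

1. Set $U:=\{s,t\}$ and $A:=\emptyset$.
2. While some pair $\{u,v\}$ of distinct vertices in $U$ is unprocessed:
   - Set $\ell(u,v):=\mathrm{Descend}(u,v)$.
   - For every node $x$ visited for the first time, add $A_x$ to $A$, and add the endpoints of its edges to $U$.
3. Form a graph $H$ on $U$. It has an edge of weight $\ell(u,v)$ for each pair, together with the edges of $A\setminus F$ at their original weights.
4. Return $\mathrm{dist}_H(s,t)$.

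**Lemma 11.** *Algorithm 1 returns $\mathrm{dist}_{G\setminus F}(s,t)$.*

*Proof.* Every edge of finite weight in $H$ represents a walk of the same length in $G\setminus F$. So the output is never too small.

For the other direction, suppose that $s$ and $t$ are connected in $G\setminus F$. By restorability, some shortest $s\leadsto t$ path $P$ in $G\setminus F$ is a $k$-route. Consider the final sets $A$ and $U$. The edges of $P\cap A$ are present in $H$. The other edges of $P$ form maximal subpaths whose endpoints lie in $U$. Let $W$ be one of these subpaths, with endpoints $u,v$. It suffices to show that $\ell(u,v)\le w(W)$.

Base paths are closed under subpaths, so $W$ is a $k$-route. It contains no edge of $A$, and $A$ includes the anchors of every node visited by $\mathrm{Descend}(u,v)$. By Lemma 8(a), at each of these nodes every list entry for $\{u,v\}$ received a route of length at most $w(W)$.

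If the descent stops at an internal node, it therefore returns a value at most $w(W)$. Otherwise it reaches a leaf with $K=2\Lambda f+1$ such routes. By Lemma 8(b), each fault lies on at most $2\Lambda$ of them. At least one avoids $F$, and again $\ell(u,v)\le w(W)$. ∎

**Lemma 12.** *At the end of Algorithm 1, $|U|=\widetilde O(f^{D+1}n^{2/D})$.*

*Proof.* Every descent leaves a node $x$ through $\mathrm{next}(x,e)$ for some $e\in F$. This child depends on $x$ and $e$, and not on the pair being processed. So over all descents, at most $f$ children of each node are visited. At most $Df^{D-1}$ nodes are visited in total, and each contributes $O(f^2\Lambda^3b)$ anchors by Lemma 10. ∎

### 4.3 Size and Running Time

*Proof of Theorem 2.* Correctness is Lemma 11.

**Representation.** Each node keeps its pairs in sorted order, and each route as the names of its pieces together with its length.

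We store $\mathrm{next}$ along the routes. Consider a piece $Q$ of a route at an internal node $x$. Segments are base paths, so by consistency each segment meets $Q$ in one interval. The value of $\mathrm{next}(x,\cdot)$ can change along $Q$ only at an end of such an interval. We store the sorted list of maximal runs on which it is constant. These lists have total length
$$O\Big(kN_x+k\sum_g|S(g)|\Big).$$
Given an edge $e\in Q$, we find its position by Lemma 7 and then find $\mathrm{next}(x,e)$ by binary search.

**Size.** The routes and anchors of a node $x$ occupy $O(f^2\Lambda^2N_x)=O(BN_x)$ words. For internal nodes this uses $b<N_x$. Charge the term $k|S(g)|$ of the run lists to the child created for $g$, which has $|S(g)|$ pairs. By Lemma 10, the total size is
$$O\Big(B\sum_xN_x\Big)=O(n^4B^D)=n^4\cdot(O(f\log n))^{2D}.$$

**Preprocessing.** At a node $x$, Lemmas 8 and 9 take $O(BN_x^2n^2)$ time. There are at most $BN_x^2$ segments, so computing $\mathrm{next}$ and the run lists fits within the same bound. By Lemma 10, the total is $O(n^6B^D)$. This also covers the time for Lemma 7.

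**Queries.** Testing a route against $F$ takes $O(kf)$ time. A descent tests at most $D+K$ routes and performs $O(D)$ binary searches, so it takes $\widetilde O(f^3)$ time. There are fewer than $|U|^2$ descents. Maintaining the sets and running Dijkstra's algorithm in $H$ take $\widetilde O(|U|^2+Df^{D+1}b)$ time. By Lemma 12, the query time is $\widetilde O(f^{2D+5}n^{4/D})$. ∎

*Proof of Corollary 3.* For the first item, take
$$D=\left\lceil\sqrt{\log n/\log(f\log n)}\right\rceil .$$
Since $f\le n^2$, both $n^{4/D}$ and $(O(f\log n))^{O(D)}$ are $2^{O(\sqrt{\log n\cdot\log(f\log n)})}$.

For the second item, we may assume that $n$ is large. Take $D=\lceil8/\varepsilon\rceil\le9/\varepsilon$. Then $n^{4/D}\le n^{0.5\varepsilon}$ and $f^{2D+5}\le f^{23/\varepsilon}\le n^{0.46\varepsilon}$. The remaining factors in the size and query time are polylogarithmic. ∎

## A Directed Graphs and Vertex Faults

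*Proof of Theorem 4.* Split each vertex into an in-copy and an out-copy, joined by an edge of weight zero. This turns vertex faults into edge faults and only doubles $n$. Pairs are now ordered.

Perturb the weights as in Lemma 7. Let $\mathcal R$ be the set of paths that are the unique $w^*$-shortest path between their endpoints in $G\setminus F$, for some $F$ with $|F|\le f$. This set is closed under subpaths and has at most $n^{2f+2}$ members. It is used only in the analysis. We make three changes to the construction.

**Routes.** In Lemma 8, let $R_i$ be a shortest simple $u_i\leadsto v_i$ path subject to
$$\sum_{e\in R_i}\lfloor n\,y(e)\rfloor\le n ,$$
if one exists. To find it, run Dijkstra's algorithm on pairs (vertex, budget used) and remove any cycles. Update the prices as before.

Every path of total price at most $1$ is a candidate, and every chosen route has total price less than $2$. Hence the final sum of prices is $Y\le1+2\eta N$. An edge used $j$ times satisfies $(1+\eta)^{j-1}<2m$, so
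$$j\le1+\frac{\Lambda+1}{\eta}\le\tau .$$
Thus Lemma 8(b) still holds.

**Children.** Give an internal node $x$ one child $\mathrm{next}(x,e)$ for each edge $e$ on its routes. This child contains the pairs whose route uses $e$. The depth is again at most $D-1$, and there are fewer than $n^{2D}$ nodes.

Each pair of a node belongs to fewer than $n$ of its children, so $\sum_xN_x=O(n^{D+1})$. Store each route as a sorted list of edges, and store $\mathrm{next}(x,\cdot)$ as a sorted table. The size and preprocessing time are $n^{D+O(1)}$.

**Anchors.** Let $c:=(2f+2D+3)\ln n$. At each node, draw $\lceil cY\rceil$ anchors independently, choosing $e$ with probability $y(e)/Y$. The routes, prices, and tree do not depend on these draws.

A path whose final price exceeds $1$ is missed with probability at most $e^{-c}$. By a union bound, with probability at least $1-1/n$ the anchors of every node hit every path in $\mathcal R$ whose final price at that node exceeds $1$. In this event, Lemma 8(a) holds at every node for all $W\in\mathcal R$. Each node has $\widetilde O(f^2b)$ anchors.

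The proof of Lemma 11 now applies with $P$ the unique $w^*$-shortest $s\leadsto t$ path in $G\setminus F$, since all of its subpaths lie in $\mathcal R$. Lemma 12 holds as before. Testing a route against $F$ takes $O(f\log n)$ time, so the query time is again $\widetilde O(f^{2D+5}n^{4/D})$. ∎
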